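\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Haus}{\mathrm{Haus}}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\hdim}{hdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Tot}{Tot}

\title{The Poincar\'e duality radical of a group is a quasi-isometry invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

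\begin{document}

\begin{abstract}
Let $G$ be a finitely generated group with $H^*(G,\bZ_2G)\neq 0$, for instance one of finite virtual cohomological dimension or finite asymptotic dimension. We show that, up to commensurability, $G$ has a largest almost normal coarse Poincar\'e duality subgroup $\Rad(G)$, and that every quasi-isometry $G\to G'$ carries cosets of $\Rad(G)$ uniformly close to cosets of $\Rad(G')$. Any almost normal coarse $PD_n$ subgroup $H$ of a finitely generated group $G$ with $e(G/H)\geq 3$ is such a radical. This removes the hypothesis of type $F_{n+1}$ from a theorem of Margolis and extends that theorem beyond infinite-ended quotient spaces. We deduce quasi-isometric rigidity results for extensions of infinite cyclic groups and of surface groups.
\end{abstract}
\maketitle

\section{Introduction}

Gromov's program asks which algebraic features of a finitely generated group can be read off from its word metric up to quasi-isometry. A basic feature to test is a decomposition of the group as an extension: one would like to recognise the kernel and the quotient geometrically, and then find their counterparts in any quasi-isometric group. In this article we show that every group in a very large class has a canonical decomposition for which this can be done.

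The decomposition need not come from a normal subgroup. Recall that $H\leq G$ is \emph{almost normal}, or \emph{commensurated}, if $H\cap gHg^{-1}$ has finite index in $H$ for every $g\in G$. When $G$ is finitely generated, the left cosets of $H$ are then the vertices of a connected locally finite graph, the \emph{quotient space} $G/H$. Margolis raised the following question in \cite{Mar21}.

\begin{ques}\label{ques:main}
Let $G$ and $G'$ be quasi-isometric finitely generated groups. For which almost normal subgroups $H\leq G$ can one find an almost normal subgroup $H'\leq G'$ with $H'$ quasi-isometric to $H$ and $G'/H'$ quasi-isometric to $G/H$?
\end{ques}

We consider subgroups that are \emph{coarse $PD_n$ groups} in the sense of Kapovich--Kleiner \cite{KK05}, with coefficients in $\bZ_2=\bZ/2\bZ$ as in \cite{Mar21}. Examples are virtually polycyclic groups and fundamental groups of closed aspherical manifolds. Finite groups are coarse $PD_0$, and \emph{coarse $PD$} means coarse $PD_n$ for some $n\geq 0$. The main theorem of \cite{Mar21} answers Question \ref{ques:main} positively when $H$ is coarse $PD_n$, the group $G$ is of type $F_{n+1}$, and $G/H$ has at least three ends. Our main result assumes neither a higher finiteness property nor anything about ends.

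\begin{thm}\label{thm:main}
Let $G$ be a finitely generated group such that $H^k(G,\bZ_2G)\neq0$ for some $k$.
\begin{enumerate}
\item There is an almost normal coarse $PD$ subgroup $\Rad(G)\leq G$ that contains a finite index subgroup of every almost normal coarse $PD$ subgroup of $G$.
\item Let $G'$ be a finitely generated group quasi-isometric to $G$. Then $H^*(G',\bZ_2G')\neq 0$, and for every $K\geq1$ there is a $C$ such that
\[d_\Haus\big(f(g\Rad(G)),\,f(g)\Rad(G')\big)\leq C\]
for every $(K,K)$-quasi-isometry $f:G\to G'$ and every $g\in G$.
\item Every such $f$ induces quasi-isometries $\Rad(G)\to\Rad(G')$ and $G/\Rad(G)\to G'/\Rad(G')$.
\end{enumerate}
\end{thm}

We call $\Rad(G)$ the \emph{Poincar\'e duality radical} of $G$. By (1) it is unique up to commensurability. The hypothesis of Theorem \ref{thm:main} holds whenever $G$ has finite virtual cohomological dimension or finite asymptotic dimension (Corollary \ref{cor:findim}). So if such a group has, say, a central element of infinite order, then every group quasi-isometric to it has an infinite almost normal coarse $PD$ subgroup. The hypothesis cannot be omitted (Example \ref{exmp:hall}). Nor can the radical in (2) be replaced by an arbitrary almost normal coarse $PD$ subgroup, as $\bZ\leq\bZ^2$ shows.

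When the quotient space has at least three ends, both the cohomological hypothesis and the maximality of the subgroup are automatic. We therefore obtain \cite[Theorem 1.4]{Mar21} with type $F_{n+1}$ replaced by finite generation.

\begin{thm}\label{thm:ends}
Let $G$ be a finitely generated group and let $H\leq G$ be an almost normal coarse $PD_n$ subgroup with $e(G/H)\geq3$. Then $H^*(G,\bZ_2G)\neq0$ and $H$ is commensurable to $\Rad(G)$. Consequently, every finitely generated group $G'$ quasi-isometric to $G$ has an almost normal coarse $PD_n$ subgroup $H'$ as in Question \ref{ques:main}.
\end{thm}

Say that a finitely generated group $Q$ has \emph{finite radical} if $H^*(Q,\bZ_2Q)\neq0$ and $Q$ has no infinite almost normal coarse $PD$ subgroup. All infinite-ended groups have finite radical. So does every finitely generated group of cohomological dimension two that is neither a virtual surface group nor a generalised Baumslag--Solitar group (Example \ref{exmp:cd2}).

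\begin{thm}\label{thm:extensions}
Let $1\to H\to G\to Q\to1$ be exact, where $H$ is coarse $PD_n$ and $Q$ has finite radical. Then $H^*(G,\bZ_2G)\neq0$ and $H$ is commensurable to $\Rad(G)$. Hence every finitely generated group $G'$ quasi-isometric to $G$ has an almost normal coarse $PD_n$ subgroup $H'$ as in Question \ref{ques:main}. If $H\cong\bZ$, then $H'$ can be taken to be infinite cyclic and normal.
\end{thm}

In particular, the class of finitely generated $\bZ$-by-($\infty$ ended) groups is quasi-isometrically rigid; the finitely presented case is in \cite{Mar21}. Combining Theorem \ref{thm:extensions} with the analysis of fibre-preserving quasi-isometries in \cite{Mos03a} and \cite[Appendix A]{Mar21} gives the following. It was proved in \cite{Mar21} for $L$ infinite-ended and of type $F_3$, and by Farb--Mosher \cite{FM02} for Schottky subgroups.

\begin{cor}\label{cor:surface}
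Let $\Sigma$ be a closed hyperbolic surface. Let $L\leq\MCG(\Sigma)$ be an infinite, finitely generated, irreducible subgroup with no infinite almost normal coarse $PD$ subgroup, and let $1\to\pi_1(\Sigma)\to\Gamma_L\to L\to1$ be the corresponding extension. Then any finitely generated group quasi-isometric to $\Gamma_L$ is, modulo a finite normal subgroup, abstractly commensurable to $\Gamma_L$.
\end{cor}

The theorem of Margolis extends results of Mosher--Sageev--Whyte \cite{MSW03}, where $G/H$ is quasi-isometric to a bushy tree, and of Vavrichek \cite{Vav13}, where $H$ is two-ended. For higher dimensional bases, a theorem of Whyte presented in \cite[\S2]{Mos03b} shows that self quasi-isometries of a uniformly contractible bundle with manifold fibres preserve the fibres, provided that supports of top dimensional classes separate the points of the base. A related approach of Kleiner is mentioned there. Theorem \ref{thm:main} needs neither uniform contractibility nor a separation property, and it produces a subgroup of $G'$. In another direction, Margolis \cite{Mar22} used the splitting theorem of Kapovich--Kleiner--Leeb \cite{KKL98} to treat Question \ref{ques:main} for central extensions and products of hyperbolic groups. Those results apply to some subgroups other than the radical and are not implied by ours. Further work on this subject is announced in \cite{Mar22,Mar24}.

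The idea of the proof is to treat all bundle structures with coarse $PD$ fibres simultaneously. A compactly supported cohomology class can be moved along any such fibre, and hence along any product of fibres. This bounds the dimension of these products, and the bound forces one of them, say $W$, to carry non-zero classes that extend to arbitrarily large products. A non-zero class on $W$ cannot be moved far from $W$, so every product lies in a neighbourhood of $W$. Thus $W$ is an approximate subgroup. The smallest subgroup that coarsely contains $W$ acts on its own cohomology with finite orbits, which makes it a coarse $PD$ group.

Several ingredients have antecedents. Moving cohomology classes and taking their stabilisers is the method of mobility sets from \cite{Mar18}, which goes back to Kleiner. Proposition \ref{prop:thom} is related to the K\"unneth theorem of \cite{Mar19} and to Kropholler's spectral sequence \cite{Kro06}. The last assertion of Proposition \ref{prop:duality} is a variant of theorems of Farrell \cite{Far75} and Margolis \cite[Theorem A]{Mar24}. Smallest subgroups attached to approximate subgroups, as in Lemma \ref{lem:hull}, are studied by Hrushovski \cite[Proposition 5.10]{Hru20}. We prove the versions that we need.

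Section \ref{sec:prelim} fixes notation. In Section \ref{sec:bundles} we study the cohomology of a single coarse bundle, and in Section \ref{sec:mobility} we relate mobility of classes to dimension and duality. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and the applications in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Coarse geometry}
All metric spaces have bounded geometry: for each $R$, the balls of radius $R$ have uniformly bounded cardinality. We write $N_R(Y)$ for the closed $R$-neighbourhood of $Y$, and a \emph{neighbourhood} of $Y$ always means a set of this form. A set is \emph{coarsely connected} if, for some $c$, any two of its points are joined by a finite sequence in the set with steps of length at most $c$. A \emph{$K$-quasi-isometry} is a $(K,K)$-quasi-isometry; in particular its image is $K$-dense.

Finitely generated groups carry word metrics and subsets carry the restricted metric. In this section and Section \ref{sec:mobility}, any proper left-invariant metric on a finitely generated group is allowed. All such metrics are coarsely equivalent. We put $\bB_R=N_R(1)$, so that $N_R(Y)=Y\bB_R$. A set lies in a neighbourhood of a subgroup $A$ if and only if it meets only finitely many right cosets $Ax$.

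\subsection*{Coarse topology}
Coefficients are in $\bZ_2$ throughout. Let $Y$ be a subset of a metric space $X$ and let $r\in\bN$. A \emph{$j$-simplex} of $Y$ is a tuple in $Y^{j+1}$, and it has \emph{scale $r$} if its diameter is at most $r$. Let $C_*(Y)$ be the chain complex spanned by all simplices of $Y$, and $C^r_*(Y)$ the subcomplex spanned by those of scale $r$. Let $C^*_r(Y)$ be the complex of \emph{finitely supported} cochains on $C_*^r(Y)$, and $H^*_r(Y)$ its cohomology. All of these vanish in negative degrees. We write $(Y,r)\leq(Y',s)$ if $Y\subseteq Y'$ and $r\leq s$. There is then a restriction map $C^*_s(Y')\to C^*_r(Y)$, written $\alpha\mapsto\alpha|$.

A chain or cochain is \emph{supported in} $A\subseteq X$ if all vertices of all simplices with non-zero coefficient lie in $A$. A cohomology class is supported in $A$ if some representative is. We use repeatedly that only finitely many cochains of a given degree are supported in a given ball.

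Both $C^r_j(Y)$ and $C_r^j(Y)$ have the $j$-simplices of scale $r$ as a basis. A linear map from one of them to a space of chains or cochains is \emph{controlled} if there is a $D$ such that the image of each simplex $\sigma$ is supported in $N_D(\sigma)$. A graded map is controlled if it is controlled in each degree. In each degree, the image of a controlled map has bounded scale. By bounded geometry, a controlled map between spaces of finite scale has a controlled transpose with respect to the pairing of chains and cochains.

\begin{lem}\label{lem:homotopy}
\leavevmode
\begin{enumerate}
\item Let $f,g:Y\to Y'$ be finite-to-one maps such that $f(\sigma)\cup g(\sigma)$ has diameter at most $s$ whenever $\sigma$ has scale $r$. Then $f^*=g^*:H^*_s(Y')\to H^*_r(Y)$.
\item A controlled augmentation-preserving chain map $\phi:C^r_*(Y)\to C_*(X)$ is homotopic to the inclusion by a controlled chain homotopy.
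\end{enumerate}
\end{lem}
\begin{proof}
For (1), use the prism homotopy. For (2), define $\eta(\sigma)$ inductively as the cone, from the first vertex of $\sigma$, on the reduced cycle $\sigma+\phi(\sigma)+\eta(\partial\sigma)$.
\end{proof}

A \emph{tower} is an inverse sequence $(V_r)_{r\in\bN}$ of modules. It is \emph{pro-zero} if for each $r$ some map $V_s\to V_r$ is zero. Two towers are \emph{pro-isomorphic} if they are isomorphic in the abelian category of pro-modules. A level-preserving map with pro-zero kernel and cokernel is a pro-isomorphism. We write $\bH^j(X)$ for the tower $(H^j_r(X))_r$. By Lemma \ref{lem:homotopy}, a coarse equivalence induces a pro-isomorphism of these towers.

For a finitely generated group $G$, the complex $C_*(G)$ is the standard free resolution of $\bZ_2$, and $\mathrm{Hom}_G(C^r_*(G),\bZ_2G)\cong C^*_r(G)$ by \cite[VIII.7.4]{Bro82}. The restriction maps on cochains are onto, so there is a Milnor exact sequence
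\begin{equation}\label{eq:milnor}
0\to{\varprojlim}^1\,\bH^{j-1}(G)\to H^j(G,\bZ_2G)\to\varprojlim\bH^j(G)\to0 .
\end{equation}

\begin{lem}\label{lem:towers}
Let $G$ be finitely generated. If $H^j(G,\bZ_2G)$ is finite for every $j$, then each $\bH^j(G)$ is pro-isomorphic to the constant tower $H^j(G,\bZ_2G)$. Moreover, $H^*(G,\bZ_2G)\neq0$ if and only if some $\bH^j(G)$ is not pro-zero. In particular, this condition is a quasi-isometry invariant.
\end{lem}
\begin{proof}
A tower of countable abelian groups either satisfies the Mittag-Leffler condition, in which case ${\varprojlim}^1$ vanishes, or has uncountable ${\varprojlim}^1$ \cite{Gra66,MM92}. Under the first hypothesis, \eqref{eq:milnor} therefore shows that each $\bH^j(G)$ is Mittag-Leffler with finite limit $H^j(G,\bZ_2G)$. Such a tower is pro-isomorphic to its limit. The second assertion follows from the first and \eqref{eq:milnor}.
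\end{proof}

We work with the following description of coarse $PD_n$ groups.

\begin{defn}\label{defn:pd}
A finitely generated group $H$ is \emph{coarse $PD_n$} if it is of type $FP_\infty$ over $\bZ_2$, $H^n(H,\bZ_2H)\cong\bZ_2$, and $H^j(H,\bZ_2H)=0$ for $j\neq n$.
\end{defn}

The definition by duality maps in \cite{KK05} implies these conditions; see \cite[\S2]{Mar21}. Conversely, by \cite[Theorem A]{Mar24}, a countable group $H$ for which $H^j(H,\bZ_2H)$ vanishes for $j<n$ and is one-dimensional for $j=n$ is coarse $PD_n$ over $\bZ_2$ in that sense.

\subsection*{Dimension}
\begin{defn}
For $Y\subseteq X$, we write $\hdim Y\leq d$ if for every $r$ there is a controlled augmentation-preserving chain map $C^r_*(Y)\to C_*(X)$ that vanishes in degrees greater than $d$.
\end{defn}

Composing with a closest point projection $X\to Y$ shows that this condition does not depend on $X$. It is invariant under coarse equivalence.

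\begin{lem}\label{lem:hdim}
If a finitely generated group $G$ has virtual cohomological dimension at most $d$, or asymptotic dimension at most $d$, then $\hdim G\leq d$.
\end{lem}
\begin{proof}
In the first case we pass to a finite index subgroup and assume that $\bZ_2$ has a projective $\bZ_2G$-resolution $P_*$ of length at most $d$. A composition of comparison maps $C_*(G)\to P_*\to C_*(G)$ is equivariant, so it is controlled at each scale.

In the second case, given $r$, partition $G$ into uniformly bounded sets so that each set of diameter at most $r$ meets at most $d+1$ of them. Choose a point in each part and order these points. Send a simplex of scale $r$ to zero if two of its entries lie in the same part, and otherwise to the increasing tuple of the corresponding chosen points. This is the required chain map.
\end{proof}

\section{Coarse bundles}\label{sec:bundles}

In this section $\Gamma$ is a finitely generated group and $H\leq\Gamma$ is an almost normal coarse $PD_n$ subgroup. Let $B=\Gamma/H$ be the vertex set of the graph in which two cosets are adjacent if they contain adjacent elements of $\Gamma$. This graph is connected and locally finite, and its metric is quasi-isometric to the one used in \cite[\S3]{Mar21}. The quotient map $p:\Gamma\to B$ is equivariant and $1$-Lipschitz. For $t\in\bN$, $b\in B$ and a simplex $\sigma=(b_0,\dots,b_i)$ of $B$, set
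\[F_t(b)\coloneqq p^{-1}(N_t(b)),\qquad F_t(\sigma)\coloneqq F_t(b_0)\cap\dots\cap F_t(b_i).\]
These are finite unions of cosets. Any two cosets are at finite Hausdorff distance, so there are constants $c(t)\in\bN$ with
\begin{equation}\label{eq:thick}
xH\subseteq F_t(p(x))\subseteq xH\bB_{c(t)}\quad\text{for all }x\in\Gamma.
\end{equation}

\begin{lem}\label{lem:fibre}
There are classes $u_t(\sigma)\in H^n_t(F_t(\sigma))$, compatible with all restriction maps and with the action of $\Gamma$, with the following property. For all $t$ and $k$ there is an $s\geq t$ such that whenever $F_t(\sigma)\neq\emptyset$:
\begin{enumerate}
\item for $j\leq k$, the image of $H^j_s(F_s(\sigma))\to H^j_t(F_t(\sigma))$ is zero if $j\neq n$ and is spanned by $u_t(\sigma)$ if $j=n$;
\item $u_s(\sigma)\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the inverse system of all $H^j_t(F)$, where $t\in\bN$ and $F$ is a finite union of cosets. For each $b$, the tower $(H^j_t(F_t(b)))_t$ is cofinal in it. For $b=p(1)$, restriction to $H$ and closest point projection to $H$ give maps
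\[H^j_t(F_t(b))\to H^j_t(H),\qquad H^j_{t+2c(t)}(H)\to H^j_t(F_t(b)).\]
By Lemma \ref{lem:homotopy} these are inverse pro-isomorphisms. By Lemma \ref{lem:towers}, the system is thus pro-zero for $j\neq n$, and pro-isomorphic to its limit $\bZ_2$ for $j=n$. The non-zero element of the limit is $\Gamma$-invariant and defines the classes $u_t(\sigma)$. This proves (1) and (2) for $0$-simplices, uniformly because $\Gamma$ is transitive on $B$.

In general, let $s'$ be the constant obtained for $0$-simplices from $2t$ and $k$, and put $s=s'+t$. If $x\in F_t(\sigma)$ and $b=p(x)$, then
\[(F_t(\sigma),t)\leq(F_{2t}(b),2t)\leq(F_{s'}(b),s')\leq(F_s(\sigma),s),\]
and both assertions follow.
\end{proof}

For $Z\subseteq B$ we form the double complex
\[D_t^{i,j}(Z)\coloneqq\bigoplus_{\sigma\in Z^{i+1}}C^j_t(F_t(\sigma)),\]
with \v{C}ech differential $\delta'$ raising $i$ and simplicial differential $\delta''$ raising $j$. The former preserves the direct sum because $F_t(\sigma)$ is empty when $\diam\sigma>2t$. There are restriction maps $D_s(Z)\to D_t(Z)$ for $s\geq t$. We also have chain maps
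\[C^*_t(p^{-1}(N_t(Z)))\xrightarrow{\ \iota\ }\Tot D_t(Z)\xrightarrow{\ \pi\ }C^*_t(p^{-1}(Z)).\]
Here $\iota$ restricts a cochain to each $F_t(b)$ with $b\in Z$, and so has image in $D^{0,*}_t(Z)$. The map $\pi$ is given by the Alexander--Whitney formula
\[(\pi\omega)(x_0,\dots,x_k)\coloneqq\sum_{i=0}^k\omega^{i,k-i}(p(x_0),\dots,p(x_i))(x_i,\dots,x_k).\]
Both maps commute with restriction, and $\pi\iota$ is the restriction map.

\begin{prop}\label{prop:thom}
For every $j$, the towers of $\bZ_2\Gamma$-modules $\bH^j(\Gamma)$ and $\bH^{j-n}(\Gamma/H)$ are pro-isomorphic.
\end{prop}
\begin{proof}
Take $Z=B$. If $\tau$ is a simplex of $\Gamma$ of scale $t$, then $\{b\mid\tau\subseteq F_t(b)\}$ is finite and non-empty. The part of $D_t(B)$ that evaluates on $\tau$ is, under $\delta'$, the cochain complex of the full simplex on this set. Hence $\iota$ identifies $H^*_t(\Gamma)$ with the cohomology of $\Tot D_t(B)$.

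The other spectral sequence of $D_t(B)$ has $E_1^{i,j}=\bigoplus_\sigma H^j_t(F_t(\sigma))$. We regard it as a first quadrant spectral sequence of pro-modules. By Lemma \ref{lem:fibre}, $E_1^{i,j}$ is pro-zero for $j\neq n$. Let $M^*_t$ be the complex of finitely supported cochains on those simplices $\sigma$ of $B$ with $F_t(\sigma)\neq\emptyset$. By the same lemma, the chain map
\[M^*_t\to E_1^{*,n},\qquad\lambda\mapsto(\lambda(\sigma)u_t(\sigma))_\sigma,\]
has pro-zero kernel and cokernel. Thus $\bH^j(\Gamma)$ is pro-isomorphic to $(H^{j-n}(M^*_t))_t$. Finally, $F_t(\sigma)$ is non-empty if $\diam\sigma\leq t$ and empty if $\diam\sigma>2t$, so the towers of complexes $(M^*_t)_t$ and $(C^*_t(B))_t$ are pro-isomorphic.
\end{proof}

The next proposition moves a class along a fibre. It will be essential that it applies to classes defined only over a subset of the base, and that $s$ does not depend on $R$.

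\begin{prop}\label{prop:move}
For all $k$ and $r$ there is an $s\geq r$ such that for every $R$ there is an $R'$ with the following property. Let $Z\subseteq B$, $x\in\Gamma$ and $y\in xH$. If $a\in H^k_s(p^{-1}(N_s(Z)))$ is supported in $N_R(x)$, then its restriction to $H^k_r(p^{-1}(Z))$ is supported in $N_{R'}(y)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:fibre}, choose $s=t_0\geq t_1\geq\dots\geq t_{k+1}=r$ so that
\[H^j_{t_i}(F_{t_i}(\sigma))\to H^j_{t_{i+1}}(F_{t_{i+1}}(\sigma))\]
has finite image for all $i,j\leq k$ and all $\sigma$. After translating, we may assume that $y=1$. Let $o=p(1)=p(x)$, and let $\alpha$ be a representative of $a$ supported in $N_R(x)$.

For $0\leq i\leq k+1$ we construct a $k$-cocycle $\omega_i\in\Tot D_{t_i}(Z)$ cohomologous to the restriction of $\iota\alpha$, and a constant $R_i$ independent of $Z$, $x$ and $\alpha$, such that:
\begin{itemize}
\item[(a)] $\omega_i(\sigma)=0$ unless $\sigma\subseteq N_{R_i}(o)$;
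\item[(b)] $\omega_i(\sigma)$ is supported in $\bB_{R_i}$ whenever $\sigma$ has dimension less than $i$.
\end{itemize}
We begin with $\omega_0=\iota\alpha$ and $R_0=R+s$.

Suppose $\omega_i$ and $R_i$ are given. For an $i$-simplex $\sigma$ of $N_{R_i}(o)$, let $V_\sigma\subseteq C^{k-i}_{t_i}(F_{t_i}(\sigma))$ be the space of cochains whose coboundary is supported in $\bB_{R_i}$. The cocycles have finite index in $V_\sigma$. Hence $V_\sigma$ has finite image in the quotient of $C^{k-i}_{t_{i+1}}(F_{t_{i+1}}(\sigma))$ by the coboundaries. There are finitely many such $\sigma$, so we can choose $R_{i+1}\geq R_i+2s$ such that every element of each of these images has a representative supported in $\bB_{R_{i+1}}$. This choice does not involve $Z$, $x$ or $\alpha$.

The cocycle condition gives $\delta''\omega_i^{i,k-i}=\delta'\omega_i^{i-1,k-i+1}$. By (b), $\omega_i(\sigma)\in V_\sigma$ for each $i$-simplex $\sigma$ of $Z\cap N_{R_i}(o)$. For these $\sigma$, choose $\beta(\sigma)$ such that $\omega_i(\sigma)|+\delta''\beta(\sigma)$ is supported in $\bB_{R_{i+1}}$, and put $\beta(\sigma)=0$ for all other $\sigma$. This defines $\beta\in D_{t_{i+1}}^{i,k-i-1}(Z)$. Set
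\[\omega_{i+1}\coloneqq\omega_i|+\delta''\beta+\delta'\beta.\]
The last term is non-zero only on $(i+1)$-simplices of $N_{R_i+2s}(o)$, so (a) and (b) hold for $i+1$.

Every component of $\omega_{k+1}$ is supported in $\bB_{R_{k+1}}$. Thus $\pi\omega_{k+1}$ represents the restriction of $a$ and is supported in $\bB_{R_{k+1}+r}$.
\end{proof}

\section{Mobility, dimension and duality}\label{sec:mobility}

Let $G$ be a finitely generated group with a proper left-invariant metric.

\begin{defn}
Let $Y,S\subseteq G$. A class $a\in H^k_r(Y)$ is \emph{mobile along $S$} if there is an $R$ such that $a$ is supported in $N_R(x)$ for every $x\in S$.
\end{defn}

\begin{lem}\label{lem:mobile}
Let $a\in H^k_r(Y)$.
\begin{enumerate}
\item If $a\neq0$ is mobile along $S$, then $S$ lies in a neighbourhood of $Y$.
\item If $Y$ is a subgroup and $S\subseteq Y$, then $a$ is mobile along $S$ if and only if $S$ lies in a neighbourhood of $\Stab_Y(a)$.
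\end{enumerate}
\end{lem}
\begin{proof}
A ball supporting a non-zero class on $Y$ meets $Y$, which gives (1). For (2), if $a$ is mobile along $S$, then the classes $x^{-1}a$ with $x\in S$ are all supported in one ball. There are finitely many of them, so $S$ meets finitely many right cosets of $\Stab_Y(a)$. Conversely, translating a representative shows that $a$ is mobile along its stabiliser, and hence along any neighbourhood of it.
\end{proof}

A \emph{bornology} on $G$ is a family of subsets that contains the finite sets and is closed under taking subsets, finite unions, products and inverses. A finite dimensional space, such as a ray, can have no compactly supported cohomology. The closure properties of a bornology provide enough homogeneity to exclude this.

\begin{prop}\label{prop:nonvanish}
Let $\cB$ be a bornology on $G$ with $\hdim Y\leq d$ for every $Y\in\cB$. Then there exist $j\leq d$, $W\in\cB$ and $r$ such that $H^j_s(Y)\to H^j_r(W)$ is non-zero whenever $Y\in\cB$ and $(Y,s)\geq(W,r)$.
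\end{prop}
\begin{proof}
All pairs $(Y,r)$ in this proof have $\emptyset\neq Y\in\cB$. Suppose the conclusion fails. As the pairs form a directed set, for each pair there is a larger one such that the restriction map on cohomology is zero in all degrees $j\leq d$. We first make this uniform.

\smallskip\noindent\emph{Claim.} For each $(Y,r)$ there is a $(Y^+,r^+)\geq(Y,r)$ such that for every $R$ there is an $R'$ with the following property. If $j\leq d$, $x\in G$, and $z\in C^j_{r^+}(Y^+)$ is a cocycle supported in $N_R(x)$, then $z|=\delta\beta$ for some $\beta\in C^{j-1}_r(Y)$ supported in $N_{R'}(x)$.
\smallskip

Choose $(V,r^+)\geq(Y^{-1}Y,r)$ with zero restriction map in degrees at most $d$, and set $Y^+=YV$. If $N_R(x)$ misses $Y$, take $\beta=0$. Otherwise pick $y\in Y\cap N_R(x)$. Since $V\subseteq y^{-1}Y^+$, the translate $y^{-1}z$ restricts to a cocycle on $V$ supported in $\bB_{2R}$. There are finitely many such cocycles. So there is an $R''$, independent of $x$, $y$ and $z$, such that the restriction of $y^{-1}z$ to $(Y^{-1}Y,r)$ has a primitive supported in $\bB_{R''}$. Translating this primitive by $y$ and restricting it to $Y\subseteq yY^{-1}Y$ proves the claim.

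Let $(Y_0,r_0)=(\{1\},0)$ and $(Y_{j+1},r_{j+1})=(Y_j^+,r_j^+)$ for $0\leq j\leq d$. Since $\hdim Y_{d+1}\leq d$, Lemma \ref{lem:homotopy} gives a controlled homotopy $\eta$ on $C^{r_{d+1}}_*(Y_{d+1})$ such that $\partial\eta+\eta\partial$ is the inclusion in degree $d+1$. Choose $(Y',s)\geq(Y_{d+1},r_{d+1})$ so that $\eta$ takes chains of degree at most $d+1$ into $C^s_*(Y')$.

By descending induction on $j=d+1,\dots,1$, we construct controlled maps $h_j:C^j_s(Y')\to C^{j-1}_{r_j}(Y_j)$ such that
\begin{equation}\label{eq:induction}
w|+h_j\delta w\ \text{ is a cocycle on $(Y_j,r_j)$ for every }w\in C^{j-1}_s(Y').
\end{equation}
Let $h_{d+1}$ be the transpose of $\eta$. Then $v|=\delta h_{d+1}v$ for every $(d+1)$-cocycle $v$, and taking $v=\delta w$ gives \eqref{eq:induction}. Suppose $h_{j+1}$ is given. For each basis element $w\in C^j_s(Y')$, the cocycle $w|+h_{j+1}\delta w$ is supported uniformly close to $w$. The claim therefore provides a controlled map $h_j$ with
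\[\delta h_jw=w|+(h_{j+1}\delta w)|\quad\text{on }(Y_j,r_j).\]
By linearity this holds for all $w\in C^j_s(Y')$. Applying it to coboundaries gives \eqref{eq:induction} for $j$.

By the claim in degree zero, every $0$-cocycle on $(Y_1,r_1)$ vanishes at $1$. Thus $w(1)=(h_1\delta w)(1)$ for all $w\in C^0_s(Y')$. Let $w$ be the indicator function of $Y'\cap\bB_m$. Then $\delta w$ is supported outside $\bB_{m-s}$. As $h_1$ is controlled, $(h_1\delta w)(1)=0$ for large $m$. This contradicts $w(1)=1$.
\end{proof}

\begin{cor}\label{cor:findim}
If $\hdim G\leq d$, then $\bH^j(G)$ is not pro-zero for some $j\leq d$. In particular, $H^*(G,\bZ_2G)\neq0$ if $G$ has finite virtual cohomological dimension or finite asymptotic dimension.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:nonvanish} to the bornology of all subsets, noting that $H^j_s(G)\to H^j_r(W)$ factors through $H^j_r(G)$. Then use Lemmas \ref{lem:towers} and \ref{lem:hdim}.
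\end{proof}

\begin{prop}\label{prop:duality}
Suppose $\bH^k(G)$ is not pro-zero, while $\bH^j(G)$ is pro-zero for $j<k$. Let $S\subseteq G$, and assume that for every $r$ there is an $s\geq r$ such that every class in the image of $H^k_s(G)\to H^k_r(G)$ is mobile along $S$. Then $\hdim S\leq k$. If $S=G$, then $G$ is coarse $PD_k$.
\end{prop}
\begin{proof}
Fix $r_0$ so large that $\bB_{r_0}$ generates $G$ and $H^k_s(G)\to H^k_{r_0}(G)$ is non-zero for all $s\geq r_0$. Given any $r\geq r_0$ and any $t$, we construct controlled chain maps
\begin{equation}\label{eq:factor}
C^t_*(S)\xrightarrow{\ \theta\ }C^{k-*}_r(G)\longrightarrow C^{k-*}_{r_0}(G)\xrightarrow{\ P\ }C^{r_0}_*(G),
\end{equation}
where the middle map is restriction, whose composition $\phi$ preserves the augmentation.

Choose $q_0=q_1\geq q_2\geq\dots\geq q_{k+1}=r$ so that $H^i_{q_{j-1}}(G)\to H^i_{q_j}(G)$ is zero for $i<k$ and $2\leq j\leq k+1$. By hypothesis there is a class $a\in H^k_{q_0}(G)$ that is mobile along $S$ and has non-zero restriction to scale $r_0$. For $x\in S$, let $\theta_0(x)$ be a representative of $a$ supported uniformly close to $x$. We define controlled maps $\theta_j:C^t_j(S)\to C^{k-j}_{q_j}(G)$ inductively for $1\leq j\leq k+1$. For a $j$-simplex $\sigma$, the cochain $\theta_{j-1}(\partial\sigma)$ is a cocycle supported uniformly close to $\sigma$. It becomes a coboundary at scale $q_j$: for $j=1$ it represents $a+a$, and for $j\geq2$ its degree is less than $k$. Up to translation only finitely many such cocycles occur, so we can choose a primitive $\theta_j(\sigma)$ supported uniformly close to $\sigma$. For $j=k+1$ the primitive has degree $-1$ and is zero. Restricting to scale $r$ and setting $\theta_j=0$ for $j>k$ gives the chain map $\theta$.

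Next choose a linear functional $c$ on $C^k_{r_0}(G)$ that vanishes on coboundaries and takes the value $1$ on the restriction of $a$. Viewed as a function on $k$-simplices, $c$ is a locally finite cycle. Let $P$ be the cap product
\[P(\beta)\coloneqq\sum_{(x_0,\dots,x_k)}c(x_0,\dots,x_k)\,\beta(x_0,\dots,x_i)\,(x_i,\dots,x_k)\]
for $\beta\in C^i_{r_0}(G)$ with $i\leq k$, and let $P=0$ for $i>k$. This is a controlled chain map, and the augmentation of $P(\beta)$ is $c(\beta)$ when $i=k$. This completes the construction of \eqref{eq:factor}. As $\phi$ vanishes above degree $k$ and $t$ was arbitrary, $\hdim S\leq k$.

Now let $S=G$. By Lemma \ref{lem:homotopy}, $\phi$ is homotopic to the inclusion by a controlled homotopy. In any given finite range of degrees, this homotopy has image in $C^{t'}_*(G)$ for some $t'\geq\max(t,r_0)$. We use this for two choices of $r$.

First choose $r$ so that $H^i_r(G)\to H^i_{r_0}(G)$ is zero for $i<k$. By \eqref{eq:factor}, $\phi$ is zero on homology in each degree $j\geq1$. So for every $t$ and $j\geq1$ there is a $t'$ such that $H_j(C^t_*(G))\to H_j(C^{t'}_*(G))$ is zero. Also $H_0(C^t_*(G))\cong\bZ_2$ for $t\geq r_0$. By Brown's criterion \cite[Theorem 2.2]{Bro87}, these conditions say that $G$ is of type $FP_\infty$ over $\bZ_2$.

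We can now choose $r$ so that $H_i(C^{r_0}_*(G))\to H_i(C^r_*(G))$ is zero for $1\leq i\leq k$. Transposing \eqref{eq:factor} and the homotopy, we see that for all $j$ and $t$, some restriction map $H^j_{t'}(G)\to H^j_t(G)$ factors through
\[H_{k-j}(C^{r_0}_*(G))\to H_{k-j}(C^r_*(G)).\]
This map is zero for $j\neq k$ and has rank one for $j=k$. Hence $\bH^j(G)$ is pro-zero for $j\neq k$. Since $\bH^k(G)$ is not pro-zero, it is pro-isomorphic to $\bZ_2$. By \eqref{eq:milnor}, $G$ is coarse $PD_k$.
\end{proof}

\begin{cor}\label{cor:pdchar}
The group $G$ is coarse $PD_n$ if and only if $\bH^n(G)$ is pro-isomorphic to $\bZ_2$ and $\bH^j(G)$ is pro-zero for $j\neq n$. In particular, being coarse $PD_n$ is a quasi-isometry invariant.
\end{cor}
\begin{proof}
Necessity is Lemma \ref{lem:towers}. Conversely, for each $r$ some map $H^n_s(G)\to H^n_r(G)$ has finite image. This image is $G$-invariant, so its elements have finite index stabilisers and are mobile along $G$. Now apply Proposition \ref{prop:duality}.
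\end{proof}

\section{QI rigidity of the radical}\label{sec:main}

We fix a finitely generated group $G$ with $H^*(G,\bZ_2G)\neq0$. By Lemma \ref{lem:towers} there is a least $k$ such that $\bH^k(G)$ is not pro-zero.

Let $\Gamma$ be a finitely generated group admitting a $K$-quasi-isometry to $G$, and let $H\leq\Gamma$ be an almost normal coarse $PD$ subgroup. Define
\[S(\Gamma,H,K)\coloneqq\bigcup\{f(H)\mid f:\Gamma\to G\text{ is a $K$-quasi-isometry},\ f(1)=1\}.\]
Composing with left translations shows that every $K$-quasi-isometry $f:\Gamma\to G$ satisfies
\begin{equation}\label{eq:S}
f(xH)\subseteq f(x)\,S(\Gamma,H,K)\quad\text{for all }x\in\Gamma.
\end{equation}
The set $S(\Gamma,H,K)$ contains $1$. It is symmetric, by \eqref{eq:S} with $f(1)=1$ and $x\in H$. It is coarsely connected because $H$ is finitely generated.

\begin{defn}
Let $\cJ(G)$, or simply $\cJ$, be the family of all subsets of finite products of balls $\bB_R$ and sets of the form $S(\Gamma,H,K)$.
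\end{defn}

This is a bornology. Each of its members lies in a symmetric, coarsely connected member containing $1$. We will deduce Theorem \ref{thm:main} from the following statement.

\begin{thm}\label{thm:technical}
There is an almost normal coarse $PD$ subgroup $J\leq G$ such that:
\begin{enumerate}
\item every member of $\cJ(G)$ lies in a neighbourhood of $J$;
\item for all $j$ and $r$ there is an $s\geq r$ such that every class in the image of $H^j_s(G)\to H^j_r(G)$ has finite $J$-orbit.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $\Rad(G)\coloneqq J$. If $H\leq G$ is almost normal and coarse $PD$, then $H\subseteq S(G,H,1)$. So $H$ meets finitely many right cosets of $J$, which proves (1).

For (2), Lemma \ref{lem:towers} shows that $H^*(G',\bZ_2G')\neq0$. Let $J'=\Rad(G')$. As $S(G,J,K)\in\cJ(G')$, the inclusion \eqref{eq:S} gives a $C_1$ such that $f(gJ)\subseteq N_{C_1}(f(g)J')$ for all $K$-quasi-isometries $f:G\to G'$ and all $g\in G$. Let $\bar f$ be a coarse inverse of $f$ with constants depending only on $K$. The same argument gives $\bar f(f(g)J')\subseteq N_{C_2}(\bar f(f(g))J)$. Since $\bar f(f(g))$ is uniformly close to $g$, \eqref{eq:thick} shows that this set lies in $N_{C_3}(gJ)$. Applying $f$ gives $f(g)J'\subseteq N_{C_4}(f(gJ))$. None of these constants depends on $f$ or $g$.

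By (2), $f$ induces a coarse equivalence between the finitely generated groups $J$ and $J'$, which is a quasi-isometry for their word metrics. Also by (2), the assignment $gJ\mapsto f(g)J'$ is well defined up to bounded error, and it takes adjacent cosets to cosets a bounded distance apart. It is therefore coarsely Lipschitz, and $\bar f$ induces a coarsely Lipschitz coarse inverse; compare \cite[Lemma 3.6]{Mar21}. This proves (3).
\end{proof}

The rest of this section proves Theorem \ref{thm:technical}. We first extend Proposition \ref{prop:move} to all members of $\cJ$.

\begin{lem}\label{lem:Jmobile}
For all $S\in\cJ$, $j$ and $r$, there exist $T\in\cJ$ containing $1$ and $s\geq r$ such that for every $Y\subseteq G$, every class in the image of $H^j_s(YT)\to H^j_r(Y)$ is mobile along $S$.
\end{lem}
\begin{proof}
We find $T$ and $s$ with a stronger property, from which the lemma follows by taking $x=1$:
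\begin{itemize}
\item[($*$)] For every $R$ there is an $R'$ such that for all $Y\subseteq G$, $x\in G$ and $y\in xS$, a class in $H^j_s(YT)$ supported in $N_R(x)$ restricts to a class in $H^j_r(Y)$ supported in $N_{R'}(y)$.
\end{itemize}
This is trivial when $S$ is a ball, and it passes to subsets. It also passes to products. Indeed, suppose $(T_2,s_2)$ works for $S_2$ at scale $r$ and $(T_1,s_1)$ works for $S_1$ at scale $s_2$. Moving the support once at each arrow of
\[H^j_{s_1}(YT_2T_1)\to H^j_{s_2}(YT_2)\to H^j_r(Y)\]
shows that $(T_2T_1,s_1)$ works for $S_1S_2$ at scale $r$.

It remains to treat $S=S(\Gamma,H,K)$. Choose an integer $r_1\geq K(r+3K)$, and let $s_1$ be given by Proposition \ref{prop:move} for $H\leq\Gamma$, degree $j$ and scale $r_1$. With $c$ as in \eqref{eq:thick}, put $T\coloneqq\bB_KS\,\bB_{Kc(s_1)+K}$ and choose $s\geq\max(Ks_1+K,\,r+2K)$.

Let $y\in xS$. There are a $K$-quasi-isometry $f:\Gamma\to G$ and an $h\in H$ with $f(1)=x$ and $f(h)=y$. Choose $g:G\to\Gamma$ with $d(f(g(w)),w)\leq K$ for all $w$. Then $g$ takes simplices of scale $r$ to simplices of scale $r_1$. Let $Z=p(g(Y))\subseteq\Gamma/H$. By \eqref{eq:thick} and \eqref{eq:S},
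\[f\big(p^{-1}(N_{s_1}(Z))\big)\subseteq f\big(N_{c(s_1)}(g(Y)H)\big)\subseteq YT.\]
We therefore have maps
\[H^j_s(YT)\xrightarrow{f^*}H^j_{s_1}(p^{-1}(N_{s_1}(Z)))\to H^j_{r_1}(p^{-1}(Z))\xrightarrow{g^*}H^j_r(Y),\]
whose composition is the restriction map by Lemma \ref{lem:homotopy}. If $a$ is supported in $N_R(x)$, then $f^*a$ is supported in $N_{K(R+K)}(1)$. By Proposition \ref{prop:move}, its image under the second map is supported in $N_{R_1}(h)$, where $R_1$ does not depend on $Y$, $f$, $h$ or $a$. The image of this class under $g^*$ is supported in $N_{KR_1+2K}(y)$. This proves ($*$).
\end{proof}

The next lemma is the central step: the bornology $\cJ$ is generated by the neighbourhoods of a single set.

\begin{lem}\label{lem:principal}
There is a symmetric, coarsely connected set $W\in\cJ$ containing $1$ such that every member of $\cJ$ lies in a neighbourhood of $W$.
\end{lem}
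\begin{proof}
Lemma \ref{lem:Jmobile} with $Y=G$ and Proposition \ref{prop:duality} show that $\hdim S\leq k$ for every $S\in\cJ$. Let $j$, $W$ and $r$ be given by Proposition \ref{prop:nonvanish}. For $S\in\cJ$, take $T$ and $s$ as in Lemma \ref{lem:Jmobile}. Since $W\subseteq WT\in\cJ$, the image of $H^j_s(WT)\to H^j_r(W)$ contains a non-zero class. This class is mobile along $S$, so $S$ lies in a neighbourhood of $W$ by Lemma \ref{lem:mobile}. Finally, replace $W$ by a larger member of $\cJ$ that is symmetric, coarsely connected and contains $1$.
\end{proof}

Call a subgroup $A\leq G$ \emph{large} if $W$, and hence every member of $\cJ$, lies in a neighbourhood of $A$. Equivalently, $W$ meets finitely many right cosets of $A$. Thus $G$ is large, and the intersection of two large subgroups is large. Conjugates of large subgroups are large because $g^{-1}Wg\in\cJ$ for every $g\in G$.

\begin{lem}\label{lem:hull}
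There is a finitely generated large subgroup $J\leq G$ such that every large subgroup contains a finite index subgroup of $J$. The subgroup $J$ is almost normal, and it contains a set $E\in\cJ$ at finite Hausdorff distance from $W$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:principal}, $W^4\subseteq W\bB_R$ for some $R$. Taking inverses, we can cover $W^4$ by finitely many left translates $t_1W,\dots,t_mW$. Choose a large subgroup $A$ that meets as few of these translates as possible. Set $E\coloneqq A\cap W^2$ and $J\coloneqq\langle E\rangle$.

The set $W$ is covered by finitely many cosets $Aw_i$ with $w_i\in W$. If $w\in W\cap Aw_i$, then $ww_i^{-1}\in E$. So $W$ lies in a neighbourhood of $E$. As $E\in\cJ$, the two sets are at finite Hausdorff distance. It follows that $J$ is large and that $E$ is coarsely connected. Since $1\in E$, the group $J$ is generated by its intersection with a ball.

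Let $A'$ be large and put $A''=A\cap A'$. By the choice of $A$, the large subgroup $A''$ meets every $t_iW$ that $A$ meets. An element $e\in E^2\subseteq A\cap W^4$ therefore lies in the same translate $t_iW$ as some $a\in A''$. Then $a^{-1}e\in A\cap W^2=E$. Hence $E^2\subseteq A''E$, and by induction $E^l\subseteq A''E$ for all $l\geq 1$. As $E$ is symmetric, $J\subseteq A''E$. But $E$ meets finitely many right cosets of $A''$, so $J\cap A''$ has finite index in $J$.

Applying this to the conjugates of $J$ shows that $J$ is almost normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical}]
Take $J$ and $E$ as in Lemma \ref{lem:hull}. Assertion (1) holds because $J$ is large.

Let $Y$ be either $G$ or $J$, the latter with the metric restricted from $G$. Given $j$ and $r$, let $T$ and $s$ be provided by Lemma \ref{lem:Jmobile} for $S=E$. By (1) we have $T\subseteq J\bB_m$ for some $m\in\bN$, so $YT\subseteq N_m(Y)$. A closest point projection $YT\to Y$ is the identity on $Y$, so the restriction map $H^j_{s+2m}(Y)\to H^j_r(Y)$ factors through $H^j_s(YT)$. Every class $a$ in its image is therefore mobile along $E$. By Lemma \ref{lem:mobile}, $\Stab_Y(a)$ is large, so it contains a finite index subgroup of $J$. Thus
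\begin{equation}\label{eq:Jfinite}
\text{$a$ has finite $J$-orbit and is mobile along $J$.}
\end{equation}

For $Y=G$ this proves (2), and it gives $\hdim J\leq k$ by Proposition \ref{prop:duality}. By Corollary \ref{cor:findim} applied to the group $J$, some tower $\bH^j(J)$ is not pro-zero. We can now apply Proposition \ref{prop:duality} to the group $J$, in the least such degree, using \eqref{eq:Jfinite} for $Y=J$. We conclude that $J$ is coarse $PD$.
\end{proof}

\begin{exmp}\label{exmp:hall}
Hall \cite{Hal54} constructed a finitely generated group whose centre is free abelian of infinite rank. By Proposition \ref{prop:thom}, an almost normal copy of $\bZ^m$ in a coarse $PD_n$ group has $m\leq n$. Hence Hall's group has no subgroup as in Theorem \ref{thm:main}(1), and the hypothesis $H^*(G,\bZ_2G)\neq0$ cannot be dropped.
\end{exmp}

\section{QI rigidity of splittings and extensions}\label{sec:applications}

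To apply Theorem \ref{thm:main} one has to identify the radical. Note that its conclusions are unaffected if either radical is replaced by a commensurable subgroup.

\subsection*{Quotient spaces with at least three ends}
\begin{proof}[Proof of Theorem \ref{thm:ends}]
Let $B=G/H$. Choose a finite connected subgraph $\Lambda$ of $B$ whose complement has three distinct infinite components $U_1$, $U_2$ and $U_3$. At every scale $t$, the coboundary of the indicator function of $U_i$ is finitely supported. It thus defines a class $a_i\in H^1_1(B)$ that lies in the image of $H^1_t(B)$ for all $t\geq1$. This class is non-zero because $U_i$ and its complement are infinite. By Proposition \ref{prop:thom} and Lemma \ref{lem:towers}, $H^*(G,\bZ_2G)\neq0$.

Let $J=\Rad(G)$. The property in Theorem \ref{thm:technical}(2) is preserved by pro-isomorphisms of towers of $\bZ_2G$-modules. So by Proposition \ref{prop:thom}, a finite index subgroup $J_0\leq J$ fixes $a_1$, $a_2$ and $a_3$. Let $g\in J_0$. Then each $gU_i$ differs by a finite set from either $U_i$ or $B\setminus U_i$.

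Suppose $g\Lambda\cap\Lambda=\emptyset$. Being connected, $g\Lambda$ misses two of the three components, say $U_1$ and $U_2$. The connected set $U_1\cup\Lambda\cup U_2$ is then either contained in $gU_1$ or disjoint from it. However, $gU_1$ contains all but finitely many points of one of $U_1$ and $U_2$, and only finitely many points of the other. This contradiction shows that $g\Lambda$ meets $\Lambda$ for all $g\in J_0$.

Hence $J$ has finite orbits in $B$, so $J\cap H$ has finite index in $J$. It has finite index in $H$ by Theorem \ref{thm:main}(1). The last assertion follows from Theorem \ref{thm:main}(3) and Corollary \ref{cor:pdchar}, with $H'=\Rad(G')$.
\end{proof}

\begin{exmp}\label{exmp:cd2}
Taking $H=1$ above shows that finitely generated infinite-ended groups have finite radical.

Now let $Q$ be finitely generated of cohomological dimension two. By Corollary \ref{cor:findim}, $\bH^j(Q)$ is not pro-zero for some $j\leq2$. Suppose $\Rad(Q)$ is infinite, so that it is coarse $PD_n$ with $n\geq1$. By Proposition \ref{prop:thom}, $\bH^{j-n}(Q/\Rad(Q))$ is not pro-zero, so $n\leq2$.

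If $n=2$, then $\bH^0(Q/\Rad(Q))$ is not pro-zero, so $Q/\Rad(Q)$ is finite. Thus $Q$ is of type $FP_2$ over $\bZ_2$ with $H^2(Q,\bZ_2Q)\cong\bZ_2$, and such a group is a virtual surface group by Bowditch \cite{Bow04}. If $n=1$, then $\Rad(Q)$ is two-ended and torsion-free, hence infinite cyclic. By Kropholler \cite{Kro90}, a finitely generated group of cohomological dimension two with an almost normal infinite cyclic subgroup is a generalised Baumslag--Solitar group, that is, the fundamental group of a finite graph of infinite cyclic groups. Outside these two classes, $Q$ has finite radical.
\end{exmp}

\subsection*{Group extensions}
\begin{proof}[Proof of Theorem \ref{thm:extensions}]
By Proposition \ref{prop:thom} and Lemma \ref{lem:towers}, $H^*(G,\bZ_2G)\neq0$. Let $J=\Rad(G)$. Since $H\cap J$ has finite index in $H$, the subgroup $JH$ contains $J$ with finite index. So $JH$ is almost normal and coarse $PD$. Proposition \ref{prop:thom} for $H\leq JH$ and Corollary \ref{cor:pdchar} show that $JH/H$ is coarse $PD$. It is almost normal in $Q$, hence finite. Thus $H$ is commensurable to $J$, and Theorem \ref{thm:main} applies.

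Suppose now that $H=\langle z\rangle\cong\bZ$. We use the fibre distortion argument of \cite[\S5]{Mar21}, which builds on \cite{Why01}. The group $\Rad(G')$ is two-ended, so it has an infinite cyclic subgroup $\langle t\rangle$ of finite index, which is almost normal in $G'$. Fix a quasi-isometry $f:G'\to G$. By Theorem \ref{thm:main}(2), there are maps $\lambda_x:\bZ\to\bZ$ for $x\in G'$ such that $f(xt^i)$ is uniformly close to $f(x)z^{\lambda_x(i)}$. These maps are coarse equivalences with uniform control, hence uniform quasi-isometries, and $\lambda_x(0)$ is uniformly bounded. So there is an $M\geq1$ with
\[|i|/M-M\leq|\lambda_x(i)|\leq M|i|+M\quad\text{for all }x\in G',\ i\in\bZ.\]

Let $g\in G'$ and choose non-zero integers $a,b$ with $gt^ag^{-1}=t^b$. For fixed $m\geq1$ we have $g^mt^{a^mi}=t^{b^mi}g^m$. Hence the distance from $f(g^m)z^{\lambda_{g^m}(a^mi)}$ to $f(1)z^{\lambda_1(b^mi)}$ is bounded independently of $i$. Every element of $G$ conjugates $z$ to $z^{\pm1}$, so $|\lambda_{g^m}(a^mi)|-|\lambda_1(b^mi)|$ is bounded in $i$. It follows that $M^{-2}\leq|a/b|^m\leq M^2$ for every $m$, and so $|a|=|b|$. Applying this to a finite generating set of $G'$, we find an $l\geq1$ such that $\langle t^l\rangle$ is normal. We take $H'=\langle t^l\rangle$.
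\end{proof}

\subsection*{Surface group extensions}
Appendix A of \cite{Mar21}, following Mosher \cite{Mos03a}, proves rigidity of $\Gamma_L$ when $L$ is irreducible, infinite-ended and of type $F_3$. It is noted there that the last two hypotheses are used only to show that quasi-isometries preserve fibres. The rest of that argument needs two pseudo-Anosov elements of $L$ with disjoint fixed point sets, and these exist in any infinite irreducible subgroup that is not virtually cyclic. We quote the result in the resulting form.

\begin{thm}[{\cite{Mos03a}, \cite[Appendix A]{Mar21}}]\label{thm:mosher}
Let $L\leq\MCG(\Sigma)$ be infinite, finitely generated, irreducible and not virtually cyclic. Suppose that for every $K$ there is a $C$ such that every $K$-quasi-isometry of $\Gamma_L$ takes each coset of $\pi_1(\Sigma)$ to within Hausdorff distance $C$ of a coset of $\pi_1(\Sigma)$. Then every finitely generated group quasi-isometric to $\Gamma_L$ has a finite normal subgroup with quotient abstractly commensurable to $\Gamma_L$.
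\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
The mapping class group has finite virtual cohomological dimension, and hence so does $L$. By Corollary \ref{cor:findim} and the hypothesis, $L$ has finite radical. As $L$ is infinite, it is not virtually cyclic. By Theorem \ref{thm:extensions}, $\pi_1(\Sigma)$ is commensurable to $\Rad(\Gamma_L)$, so Theorem \ref{thm:main}(2) verifies the hypothesis of Theorem \ref{thm:mosher}.
\end{proof}

\begin{thebibliography}{MSW03}

\bibitem[Bow04]{Bow04} B.~H. Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004).

\bibitem[Bro82]{Bro82} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics, vol.~87, Springer, 1982.

\bibitem[Bro87]{Bro87} K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987).

\bibitem[Far75]{Far75} F.~T. Farrell, \emph{Poincar\'e duality and groups of type (FP)}, Comment. Math. Helv. \textbf{50} (1975).

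\bibitem[FM02]{FM02} B.~Farb and L.~Mosher, \emph{The geometry of surface-by-free groups}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[Gra66]{Gra66} B.~I. Gray, \emph{Spaces of the same $n$-type, for all $n$}, Topology \textbf{5} (1966).

\bibitem[Hal54]{Hal54} P.~Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) \textbf{4} (1954).

\bibitem[Hru20]{Hru20} E.~Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

\bibitem[KK05]{KK05} M.~Kapovich and B.~Kleiner, \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. \textbf{69} (2005).

\bibitem[KKL98]{KKL98} M.~Kapovich, B.~Kleiner and B.~Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology \textbf{37} (1998).

\bibitem[Kro90]{Kro90} P.~H. Kropholler, \emph{Baumslag--Solitar groups and some other groups of cohomological dimension two}, Comment. Math. Helv. \textbf{65} (1990).

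\bibitem[Kro06]{Kro06} P.~H. Kropholler, \emph{A generalization of the Lyndon--Hochschild--Serre spectral sequence with applications to group cohomology and decompositions of groups}, J. Group Theory \textbf{9} (2006).

\bibitem[Mar18]{Mar18} A.~Margolis, \emph{Quasi-isometry invariance of group splittings over coarse Poincar\'e duality groups}, Proc. Lond. Math. Soc. (3) \textbf{116} (2018).

\bibitem[Mar19]{Mar19} A.~Margolis, \emph{Groups of cohomological codimension one}, Ann. Inst. Fourier, published online 2026, arXiv:1908.08826.

\bibitem[Mar21]{Mar21} A.~Margolis, \emph{The geometry of groups containing almost normal subgroups}, Geom. Topol. \textbf{25} (2021), arXiv:1905.03062.

\bibitem[Mar22]{Mar22} A.~Margolis, \emph{Discretisable quasi-actions I: Topological completions and hyperbolicity}, arXiv:2207.04401.

\bibitem[Mar24]{Mar24} A.~Margolis, \emph{Coarse homological invariants of metric spaces}, arXiv:2411.04745.

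\bibitem[MM92]{MM92} C.~A. McGibbon and J.~M. M{\o}ller, \emph{On spaces with the same $n$-type for all $n$}, Topology \textbf{31} (1992).

\bibitem[Mos03a]{Mos03a} L.~Mosher, \emph{Fiber respecting quasi-isometries of surface group extensions}, preprint, 2003.

\bibitem[Mos03b]{Mos03b} L.~Mosher, \emph{Homology and dynamics in quasi-isometric rigidity of once-punctured mapping class groups}, arXiv:math/0308065.

\bibitem[MSW03]{MSW03} L.~Mosher, M.~Sageev and K.~Whyte, \emph{Quasi-actions on trees I. Bounded valence}, Ann. of Math. (2) \textbf{158} (2003).

\bibitem[Vav13]{Vav13} D.~M. Vavrichek, \emph{The quasi-isometry invariance of commensurizer subgroups}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem[Why01]{Why01} K.~Whyte, \emph{The large scale geometry of the higher Baumslag--Solitar groups}, Geom. Funct. Anal. \textbf{11} (2001).

\end{thebibliography}
\end{document}
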